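# Convergence of the parafermionic interface of the Ashkin-Teller model to SLE

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ikhlef and Rajabpour conjectured that the curve created by two boundary parafermions in the critical Ashkin-Teller model converges to ${\rm SLE}(4,\sqrt g-1,\sqrt g-1)$, where $g$ is the Gaussian coupling. We prove this for the isotropic model at every $4/3<g<4$, in polygons aligned with the lattice that carries the curve. With flat boundary conditions we obtain ${\rm SLE}(4,\sqrt g/2-1,\sqrt g/2-1)$ in every simply connected domain, for $4/3<g\le4$. The proof builds on recent free-field theorems for the six-vertex model. Its main new step is a height-gap lemma.

## 1. Introduction

Convergence of a lattice interface to Schramm-Loewner evolution (SLE) [2] is usually proved by computing the limit of one martingale. For the Ising model, this martingale is a discrete holomorphic fermion [3]. For the discrete Gaussian free field (GFF), it is the conditional mean of the field. The hard step there is the *height-gap lemma* of Schramm and Sheffield [4]: seen from far away, each side of a contour line carries a constant boundary height.

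Ikhlef and Rajabpour [1] found a parafermion along the critical line of the Ashkin-Teller (AT) model, by passing to an ${\rm O}(n=1)$ loop model [5]. Two such operators on the boundary create a curve $\gamma$. They conjectured that its limit is ${\rm SLE}(4,\sqrt g-1,\sqrt g-1)$.

Much has since been proved about the underlying six-vertex height. It converges to the GFF in the plane [6, 7] and in domains with flat boundary conditions [7, 8]. The AT current clusters converge to two-valued sets of this field [7], as conjectured in [9] following the double Ising case [10]. Random-cluster interfaces have also been identified [11, 12]. An ${\rm SLE}_4$ limit is known for real-valued Lipschitz surfaces at one boundary amplitude, while the companion result for integer heights concerns the field only [13].

These results do not identify $\gamma$ when $g<4$. Exploring a current cluster leaves a flat boundary, whose continuum height is fixed by symmetry. Exploring $\gamma$ leaves a boundary field on both sides of a fractal curve. For such boundary conditions, neither the mean height nor boundary mixing is provided by [8].

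We prove the height-gap lemma for $\gamma$ and deduce the conjecture. By Fatou's theorem, the boundary height is nearly constant near a typical point of $\gamma$. If two different constants could occur, we could graft both onto one small piece of the curve, which is a contradiction. The discrete Cauchy-Riemann relations are not used.

Section 2 defines the model and states the results. Section 3 treats bounded boundary conditions, and Section 4 proves the height-gap lemma. Section 5 identifies the SLE. Section 6 computes the boundary height needed for the conjecture.

## 2. The Ashkin-Teller model

### 2.1. Heights and loops

The isotropic model has bond weight $\exp[\beta(\sigma_i\sigma_j+\tau_i\tau_j)+\alpha\,\sigma_i\sigma_j\tau_i\tau_j]$. Its critical line is
$$\sinh2\beta=e^{-2\alpha},\qquad c:=\coth2\beta=2\cos(\lambda/2)\in(1,2],\qquad g=4(\pi-\lambda)/\pi .$$

Its graphical expansion is a six-vertex model on the medial lattice $\delta\mathbb Z^2$ (see [1]). We describe it by integer heights $h$ on the faces, even on even faces, with adjacent heights differing by $1$. A vertex has weight $c$ if it is a *saddle*, with faces $k,k+1,k,k+1$, and weight $1$ otherwise.

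The ${\rm O}(n=1)$ loops occupy the edges between heights $2k-1$ and $2k$. A vertex with four occupied edges is split in either way with probability $1/2$.

Let $L_k$ be the lattice of faces with the parity of $k$, joined diagonally. Attach an independent uniform variable $U\in[0,1]$ to each medial vertex, and define:

- $\omega^{\ge k}$: the edges of $L_k$ with both ends $\ge k$, where at a saddle $(k-1,k)$ we also require $U\ge1-1/c$;
- $\omega^{\le k}$: the edges with both ends $\le k$, where at a saddle $(k,k+1)$ we also require $U\le1/c$;
- $\omega^k=\omega^{\ge k}\cap\omega^{\le k}$;
- $\pi^+\subset\omega^{\ge0}$ and $\pi^-\subset\omega^{\le-1}$, defined likewise with the requirements $U\ge1/2$ and $U<1/2$.

The percolations $\pi^\pm$ are dual to each other, and the loops between heights $-1$ and $0$ separate them. An edge of $\omega^k$ has weight $1$ whatever the other two faces are. A circuit of $\omega^k$ therefore decouples its two sides.

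### 2.2. Boundary conditions and results

A *state of bound $K$* is the model on a finite set of free faces. The other faces form a connected set on which $h$ is prescribed, with $|h|\le K$. At a vertex with three prescribed faces, the weight may be any positive function of the fourth. Prescribed values that touch no free face are irrelevant, and we truncate them when convenient. We do not distinguish domains whose boundaries differ by a bounded number of lattice steps.

A *$+$ wall* is a piece of boundary lined by a path of $L_0$ on which $h\ge0$, with the following property. When both ends of an edge are $0$, the inner face gets at least as much weight for $+1$ as for $-1$. Conditioning a path to lie in $\omega^{\ge0}$ or $\pi^+$, given its outer side, creates such a wall: the two weights are $(c,1)$, $(1,1)$ or $(1,c/2)$.

The wall is *flat* if $h=0$ on it and the weights are $(1,1)$. The *flat state* inside a simple circuit of $L_0$ has a flat wall all around. The *mirror symmetry* $h\to-1-h$, $U\to1-U$, combined with a shift by one face, exchanges $\pi^\pm$ and defines $-$ walls.

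A *Dobrushin state* is bounded by a $+$ wall and a $-$ wall meeting at points $a,b$. We count their edges in $\pi^+$ and $\pi^-$ respectively, and let $\gamma$ be the interface from $a$ to $b$. Conditioning on initial and final segments of $\gamma$ gives another Dobrushin state.

The *vacant* boundary condition allows no occupied boundary edge except at $a$ and $b$. The boundary heights then alternate between $0,1$ on one arc and between $-2,-1$ on the other. This is the loop form of the condition ${\rm BC}_1$ of [1].

**Theorem 1.** *Let $4/3<g<4$. Let $\Omega$ be a polygon with sides parallel to the axes of the medial lattice, and let $a\ne b$ be boundary points other than corners. In lattice polygons whose corners and marked points converge to those of $\Omega$, with vacant boundary conditions, $\gamma$ converges in law to ${\rm SLE}(4,\sqrt g-1,\sqrt g-1)$.*

The force points lie immediately on both sides of $a$. Curves are mapped conformally to the unit disc and compared in the uniform distance, up to reparametrisation.

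Let $G_D\sim-\frac1{2\pi}\log|z-w|$ be the Dirichlet Green function. Throughout, the GFF has covariance $vG_D$, where $v=8/(\pi g)$.

**Theorem 2.** *Let $4/3<g\le4$. Take Dobrushin states of fixed bound whose domains converge to $(\Omega,a,b)$ in the Carathéodory sense. Suppose that $h$ converges to the GFF with constant values $-\frac12\pm m_\pm$ on the two arcs. Then $\gamma$ converges to*
$${\rm SLE}(4,\;m_-\sqrt g-1,\;m_+\sqrt g-1).$$
*Given the limit curve, the field is a GFF in its complement, with values $-\frac12\pm1/\sqrt g$ on its two sides. For flat walls, the hypothesis holds in every simply connected domain, with $m_\pm=1/2$.*

### 2.3. Known results

**(K1)** [8] Under Carathéodory convergence, flat states converge to the zero-boundary GFF. With a flat $+$ wall and a flat $-$ wall, the limit is the GFF with boundary values $0$ and $-1$.

**(K2)** [8] Consider simply connected domains with uniformly bounded boundary heights. At macroscopic distance from the boundary, $\mathbb E[h(z)]$ differs from its circle averages by $o(1)$, uniformly as $\delta\to0$.

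Both statements require convergence of the plane correlations. This is proved in [6] for $\sqrt3\le c\le2$ and in [7] for $1<c\le2$.

**(K3)** [14] If the boundary heights are bounded by $K$ and the domain contains $[-2r,2r]^2$, then with probability at least $p(K,k)>0$ this square contains a circuit of adjacent faces with $h\ge k$ around $[-r,r]^2$. Here and below, $r/\delta$ is large.

**(K4)** [6] Take independent flat states in disjoint domains, and declare all other edges open. Every annulus of ratio $2$ contains a surrounding circuit of $\omega^{\ge0}$ with probability at least $p_0>0$. This is the circuit estimate for $\bigcup_{k\in4\mathbb Z}\omega^k$, combined with its monotonicity in the domain and the symmetry $h\to-h$.

**(K5)** [15] Consider quadrilaterals of the slit domain with two opposite sides on the same boundary arc. Suppose that, uniformly over stopping times, those of large modulus are crossed with probability at most a constant less than $1$. Then this probability tends to $0$ as the modulus grows, and the same holds for unforced crossings of annuli. The curves are tight, and their limits are Loewner curves with continuous driving functions. Convergence also holds in the capacity parametrisation.

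**(K6)** [16, Theorem 2.4] Take such a Loewner curve, meeting the boundary in a set of zero harmonic measure. Let $\mathfrak h_t$ be bounded and harmonic in the slit domain, equal to $\pm1$ on the sides of the curve and to $\pm(1+\rho_\pm)$ on the two arcs, with $\rho_\pm>-2$. If each $\mathfrak h_t(z)$ is a continuous local martingale until $z$ is swallowed, the curve is ${\rm SLE}(4,\rho_-,\rho_+)$.

We also use Beurling's estimate. In particular, a connected subset of a domain with small diameter has a small image under the uniformising map, uniformly along a convergent sequence of domains.

## 3. Bounded boundary conditions

### 3.1. Monotonicity

**Lemma 1.**

(i) *States satisfy the FKG inequality and are monotone in the boundary heights. This remains true given the configuration outside any set.*

(ii) *Replacing a $+$ wall by a flat one, and lowering the other boundary heights, lowers the law.*

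(iii) *A state of bound $K$ can be coupled with a family $h^0$ of flat states, filling its domain up to a bounded distance, so that $|h-h^0|\le K'(K)$ everywhere.*

*Proof.* Up to a constant, a vertex contributes a factor $c$ for each diagonal with equal ends. Since $c\ge1$, this is a convex gradient interaction. The FKG lattice condition holds and is unaffected by one-face weights. Holley's criterion gives (i) and (ii). In (ii), a face next to a wall vertex of height $\ge2$ is already at least $1$.

For (iii), take the outermost circuits of $L_0$ made of free faces, and condition on $h$ on and outside them, where it is bounded. Run the heat-bath dynamics for $h$ and $h^0$ with the same random numbers. The dynamics is monotone and commutes with even shifts. It therefore preserves $h^0-K'\le h\le h^0+K'$ for a large even $K'$. ∎

The next lemma is a form of absolute-value FKG [14, 17].

**Lemma 2.**

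(i) *Take nonnegative boundary heights, with unmodified weights or flat walls. Conditioning some edges to lie in $\omega^0$ jointly decreases $|h|$ and increases $\omega^0$.*

(ii) *Let $\mu_{D'}$ and $\mu_D$ be flat states with $D'\subset D$, and let $S$ depend on a connected region $W\subset D'$. Then*
$$\mu_{D'}(S)\ge\mu_D\big(S,\ \text{a circuit of }\omega^0\text{ in }\overline{D'}\text{ surrounds }W\big).$$

*Proof.* Given $|h|$, the signs of the odd faces form an Ising ferromagnet with $+$ or free boundary conditions. A disagreement across $e\in L_0$ has weight $j_e=1/c$ if both ends of $e$ vanish, and $j_e=0$ otherwise. Revealing that $e\in\omega^0$ sets $j_e=1$, and revealing the opposite sets $j_e=0$. The weight of $|h|$ is its six-vertex weight times the Ising partition function $Z(j)$.

The function $Z$ is increasing, and Griffiths' second inequality gives $Z(j\wedge j')Z(j\vee j')\ge Z(j)Z(j')$. The maximum of two absolute heights has couplings $j\wedge j'$. Their minimum has couplings at least $j\vee j'$. So Holley's criterion holds between ordered sets of revealed data, provided each edge is revealed after its four faces. By Griffiths' inequality again, the probability of $e\in\omega^0$ given $|h|$ increases with $j$. Revealing variables one at a time thus gives a monotone coupling, which proves (i).

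For (ii), view $\mu_{D'}$ as $\mu_D$ conditioned on $\partial D'\subset\omega^0$. Run the coupling inwards until the $\mu_D$ sample shows its outermost such circuit. That circuit is open in both samples, so we may use the same flat configuration inside it. ∎

The sign of $h$ is constant along a dual path that avoids $\omega^0$. Hence **between two nested circuits, one in $\omega^{\ge0}$ and one in $\omega^{\le0}$, there is a circuit of $\omega^0$.**

### 3.2. Circuits

An *$M$-circuit* in an annulus is a surrounding circuit of adjacent faces with $|h|\le M$. Conditioning on the outermost one and its exterior leaves a bounded state.

**Lemma 3.** *Fix $K,L,\eta$ and an aspect ratio. There is $M$ such that, in every state of bound $K$, an annulus of radius $r$ within distance $Lr$ of the prescribed faces contains an $M$-circuit with probability at least $1-\eta$.*

*Proof.* By Lemma 1(iii), duality and symmetry, it suffices to show that in flat states a crossing of the annulus with $h^0<-M$ is unlikely.

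Let $D_j$ be the union of the interiors of the outermost circuits of $\omega^{\le-2j}$. These circuits lie in $\omega^{-2j}$, so given $D_j$ the field inside is flat at height $-2j$. By (K4) and FKG, with probability at least $p>0$ there is a connected set of edges that surrounds the hole of the annulus and reaches the outside of the domain, each edge being in $\omega^{\ge-2j}$ or outside $D_j$. This set avoids $\partial D_{j+1}$, and hence $\overline{D_{j+1}}$.

So $\overline{D_j}$ crosses the annulus with probability at most $(1-p)^j$. A crossing with $h^0<-2j-2$ lies in $\overline{D_j}$. ∎

Let $T$ be compact and connected, and let $V$ be a neighbourhood of $T$ inside the domain. We say that $T$ is *$+$sealed* if $V$ contains a connected union of circuits with $h\ge1$, whose interiors lie in $V$ and cover a fixed neighbourhood of $T$. We define *$-$sealed* using $h\le-2$.

All four edges around an odd face with $h\ge1$ lie in $\pi^+$. A $+$seal therefore carries a connected subset of $\pi^+$. It meets every $\pi^+$ path from $T$ to the outside of $V$, and it keeps $\gamma$ away from $T$.

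**Lemma 4.** *If an event has probability at least $p$ and is increasing in the variables in $V$, then it occurs together with a $+$seal with probability at least $p'>0$. The constant depends only on $p,K,T,V$ and the distance to the boundary. The mirror statement holds too.*

*Proof.* Cover $T$ by a finite chain of overlapping small squares. It suffices to add the circuits of (K3) around them one at a time.

Condition on the configuration outside an enlargement of one square, contained in $V$. By Lemma 3 and Markov's inequality, except on an event of probability $p/2$, an $M$-circuit near its boundary has conditional probability at least $1/2$. By (K3), the required circuit then has conditional probability bounded below. Conclude with the conditional FKG inequality. ∎

This use of locally monotone events goes back to Kesten [18]. Sealing two concentric circles with opposite signs shows that any event not involving an annulus can be combined with an $\omega^0$ circuit in that annulus.

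**Lemma 5 (transfer).** *Let $\mu,\mu'$ be states of bound $K$ and equal mesh. Suppose that their domains contain $B(x,5r)$ and have boundary within distance $Lr$. Let $S$ depend on $B(x,r)$, and let $A$ depend on the complement of $B(x,5r)$. If $\mu(S)\ge p$ and $\mu'(A)\ge p$, then $\mu'(S\cap A)\ge p'(p,K,L)>0$.*

*Proof.* Let $C_i$ be the event that there is an $\omega^0$ circuit between the radii $ir$ and $(i+1)r$. By Lemma 4, $\mu(S\cap C_1\cap C_3)\ge p_1$ and $\mu'(A\cap C_2)\ge p_2$.

Conditioning on the outermost circuit in $C_3$ gives a flat domain $D\supset B(x,3r)$ with $\mu_D(S\cap C_1)\ge p_1$. Under $\mu'$, the outermost circuit in $C_2$ bounds a flat domain $D'\subset D$. Lemma 2(ii) gives $\mu_{D'}(S)\ge p_1$. Take $p'=p_1p_2$. ∎

### 3.3. The field

**Proposition 6.** *Take states of bound $K$ with $\delta\to0$, whose prescribed sets converge in the spherical Hausdorff metric to the complement of an open set $D\neq\mathbb C$. Then $h$ is tight as a distribution on $D$, and every limit has the form*
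$$\Phi=\Gamma+H .$$
*Here $\Gamma$ is a zero-boundary GFF in $D$, and $H$ is an independent random harmonic function with $|H|\le K'$. Moreover, $H$ is determined by $\Phi$.*

We do not need $H$ to be deterministic, so boundary mixing is not required. The proof is related to the martingale characterisation of the GFF in [19].

*Proof.* By Lemma 1(iii) and (K1), the field is tight, and on each component any limit is a GFF plus a function bounded by $K'$. Since $h^0$ is symmetric and $h-h^0$ is bounded, means converge as well.

Let $B$ be a small disc in $D$. Let $f$ be smooth, supported in $B$ and orthogonal to harmonic functions. Condition on the outermost $M$-circuit in an annulus of $B$ around the support of $f$. Apply (K2), then let $M\to\infty$ using Lemma 3. This gives
$$\mathbb E[\Phi(f)\mid\Phi\text{ outside }B]=0.\tag{1}$$

Now shrink $B=B_0$ through concentric discs $B_t$ to a point. For any test function $f$, let $f^t$ be obtained by sweeping its part in $B_t$ onto $\partial B_t$ with harmonic measure. For the GFF, the increments of $t\mapsto\Phi(f^t)$ form a continuous process with deterministic quadratic variation, of total $vG_B(f,f)$.

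By Lemma 5, the law of our $\Phi$ near $B$ is absolutely continuous with respect to the GFF, so it has the same property. By (1), after smoothing in $t$, the process is a martingale. Lévy's theorem shows that $\Phi(f)-\Phi(f^0)$ is Gaussian, of variance $vG_B(f,f)$, and independent of the field outside $B$. Hence, for $u\in C_c^\infty(B)$,
$$\mathbb E\big[\Phi(-\Delta u)\,e^{i\Phi(f)}\big]=iv\Big(\int uf\Big)\,\mathbb E\big[e^{i\Phi(f)}\big].$$

This identity is linear in $u$, so it holds for all $u\in C_c^\infty(D)$. It says that $e^{vG_D(f,f)/2}\,\mathbb E[e^{i\Phi(f)}]$ is invariant under $f\to f-\Delta u$. The variables $\Phi(-\Delta u)$ thus define a zero-boundary GFF $\Gamma$, and $H=\Phi-\Gamma$ is harmonic and independent of $\Gamma$.

Finally, $H(z)$ is the limit of $\Phi$ tested against smoothed harmonic measures of an exhaustion of $D$. The GFF from the first paragraph vanishes in this limit, so $|H|\le K'$. ∎

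Suppose that $z_1,\dots,z_N$ lie in a simply connected domain $D$, at distances $d_j$ from the boundary, with $d_{j+1}\le d_j/2$. The associated *probe* $\nu$ is the average of $N$ standard radial bumps of mass one, with centres $z_j$ and radii $d_j/2$. The hyperbolic distance between $z_i$ and $z_j$ grows at least linearly in $|i-j|$, so
$$\mathbb E\big[(\Phi(\nu)-H(\nu))^2\big]=vG_D(\nu,\nu)\le C/N.\tag{2}$$
By Fatou's theorem, $H$ has a nontangential limit $H(\zeta)$ at almost every prime end $\zeta$, for harmonic measure. By (2), probes along the conformal ray to $\zeta$ recover this value from $\Phi$.

### 3.4. Walls

We describe boundary arcs, and half-discs centred on them, in the coordinates of the unit disc.

**Lemma 7.** *Suppose that an open boundary arc $\Theta$ of a component of $D$ is a limit of $+$ walls.*

(i) *Almost surely, $H\ge0$ almost everywhere on $\Theta$.*

(ii) *Let $\Lambda$ be a half-disc centred on $\Theta$, and let $\eta>0$. There is a compact set $J\subset\Lambda\cap D$ such that, for small $\delta$, a $\pi^+$ path in $\Lambda$ joins the wall to $J$ with probability at least $1-\eta$.*

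*For $-$ walls, the same holds with $H\le-1$ and $\pi^-$.*

*Proof.* (i) For almost every $\zeta\in\Theta$, the ray to $\zeta$ ends at a point $x$. By Beurling's estimate, for small $r$ the component of the lattice domain in $B(x,r)$ containing a late point $z$ of the ray meets the boundary only along the wall.

For $1\le i\le n$, put $r_i=100^{-i}r$ and
$$A_i=B(x,r_i)\setminus B(x,r_i/2),\qquad A_i'=B(x,r_i/10)\setminus B(x,r_i/20).$$
Take $z$ so late that the rest of the ray lies well inside $A_n'$. By Lemma 3, at least half of the $A_i$ contain $M$-circuits with probability at least $1-2\eta$, where $M$ does not depend on $n$.

Explore inwards. Suppose that we find an $M$-circuit in $A_i$, and let $U$ be the component of $z$ inside it. Consider the auxiliary state in which the whole interior of the circuit is free, with boundary heights $\min(h,0)$ on even faces and $\min(h,-1)$ on odd faces. It has an $\omega^0$ circuit in $A_i'$ with probability at least $p(M)$.

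Condition the auxiliary state on the wall of $U$ lying in $\omega^0$. By Lemma 2(i), applied to $-h$, this probability increases. By Lemma 1(ii), the conditioned law lies below the true law in $U$. So, with conditional probability at least $p(M)$, some circuit in $A_i'$ has all its edges within $U$ in $\omega^{\ge0}$.

For large $n$, this succeeds at some scale with probability at least $1-3\eta$. Inside the outermost such circuit, the field dominates a flat state. By (K1) and (2), a probe beyond $z$ satisfies $\Phi(\nu)\ge-\eta$ with probability at least $1-4\eta$ when $N$ is large. This proves (i).

(ii) Choose $\zeta$ and $r$ as above, so that the component of $z$ in $B(x,r)$ lies in $\Lambda$. Condition on the outermost $M$-circuit in $A_1$, which exists with probability at least $1-\eta/2$. In $U$, reveal the $\pi^+$ clusters of the wall.

If (ii) fails, then along a subsequence, with probability at least $\eta/2$, these clusters avoid compact sets that exhaust $D$. On that event the unexplored component of $z$ contains any given probe on the tail of the ray, for small $\delta$. Its boundary near $x$ is now a $-$ wall. The mirror of the argument for (i) gives $\Phi(\nu)\le-2/3$ with conditional probability close to $1$, for late probes with large $N$. This contradicts (i). ∎

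**Corollary 8.** *Dobrushin states of bound $K$ satisfy the hypothesis of (K5) uniformly. In particular, a limit curve almost surely avoids any given prime end other than its endpoints.*

*Proof.* Otherwise, there are quadrilaterals along (say) $+$ walls whose moduli tend to infinity and whose crossing probabilities tend to $1$. In suitable half-plane coordinates they contain half-annuli $\{1/R<|z|<R\}$ with $R\to\infty$. Rescale so that the point with coordinate $i$ is at distance $1$ from the boundary.

If the mesh tends to $0$, Lemma 7(ii) gives $\pi^+$ arms from both sides. Lemma 4 joins them with probability bounded below, which blocks the crossing.

If the mesh stays bounded below, a crosscut of bounded lattice length separates the two ends. Condition on an $M$-circuit around it, at a large fixed distance. Only boundedly many configurations remain, and by Lemma 1(ii) we may take the wall flat. Raising the faces near the crosscut to heights $\ge-1$ is admissible, and the variables $U$ can then put the edges along it in $\pi^+$. So the crossing is again blocked with probability bounded below. ∎

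## 4. The height gap

Fix a subsequential limit $(\gamma,\Phi)$ of bounded Dobrushin states in $\Omega$. Applying Proposition 6 given the lattice curve, we write $\Phi=\Gamma+H$ on $\Omega\setminus\gamma$.

**Proposition 9.** *There is a constant $h_*\ge1/2$ with the following property. Almost surely, in every component on the $\pm$ side of $\gamma$, the function $H$ has boundary value $-\frac12\pm h_*$ at almost every boundary point lying in $\Omega$.*

Run an independent Brownian motion from a point $z_0$ until it hits $\gamma\cup\partial\Omega$. Consider the limit of $H$ along it, on the event that $z_0$ is on the $+$ side and the motion ends in $\Omega$. Call a number a *value* if it lies in the support of this limit for some $z_0$, in our model or in its mirror image. Values are nonnegative by Lemma 7. We must show that there is at most one.

### 4.1. Zooming in at a typical point

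**Lemma 10.** *Let $I_1,I_2$ be open intervals, each containing a value. There are two convergent sequences of bounded Dobrushin states, with the same meshes tending to $0$, as follows. Each limit domain contains $B(0,1)$ and has distinct marked points. In the $i$-th limit, let $O$ be the component of $0$ in the complement of the curve.*

(a) *With positive probability, $0$ is on the $+$ side, $\frac14\le{\rm dist}(0,\gamma)\le\frac12$, and $H$ equals a constant of $\overline{I_i}$ on $O$.*

(b) *There is a prime end $\zeta_0$ in the open $+$ arc such that $H$ is almost surely constant on $O$ on the event*
$$E=\{\tfrac14<{\rm dist}(0,\gamma)<\tfrac12,\ \ O\text{ contains a half-disc at }\zeta_0\}.$$

*Proof.* Fix $I=I_i$ and a corresponding $z_0$. Choose a compact set $\Omega'\subset\Omega\setminus\{z_0\}$ so that, with positive probability, the motion ends in the interior of $\Omega'$ with limit in $I$. Let $y$ range over a grid of mesh $r/100$ in $\Omega'$.

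Let $F_y$ consist of $\gamma$ explored from each end until it hits $B(y,r)$, and let $D_y$ be the remaining domain. Fix a continuous function $0\le\chi\le1$ that is positive exactly on $(\frac14,\frac12)$. Put
$$\bar w(y)=G_{D_y}(z_0,y),\qquad w(y)=G_{\Omega\setminus\gamma}(z_0,y)\,\chi\big({\rm dist}(y,\gamma)/r\big)\,\mathbf 1_{\{y\text{ on the }+\text{ side}\}},$$
with $\bar w=0$ if $\gamma$ misses the ball. Then $w\le\bar w$. At fixed $r$, we let $\delta\to0$ jointly with these weights and with the conditional laws given $F_y$. Writing $e(y)=\int_{B(y,r/8)}|\nabla H|^2$, we claim that, as $r\to0$,
$$\sum_y\mathbb E[\bar w(y)]\le C,\qquad\sum_y\mathbb E[w(y)e(y)]\to0,\qquad\sum_y\mathbb E[w(y);H(y)\in I]\ge p>0.\tag{3}$$

*First estimate.* Up to a constant, $\bar w(y)$ is at most the probability that the motion reaches $B(y,r/2)$ within $D_y$. The two tips are joined through $B(y,r)$, so leaving $B(y,Lr)$ is an unforced crossing. For a fixed large $L$, the rest of the curve thus stays in $B(y,Lr)$ with conditional probability at least $1/2$.

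The sum is therefore at most a constant times the mean number of $y$ within $r$ of $\gamma$ that the motion approaches within $Lr$ before being stopped. This mean is bounded, because each such approach gives a fixed chance of hitting $\gamma$ nearby.

*Second estimate.* Since $H$ is bounded, $\int G_{\Omega\setminus\gamma}(z_0,\cdot)\,|\nabla H|^2\le C$. By Harnack's inequality, the sum is controlled by the part of this integral within distance $r$ of $\gamma$. Its mean tends to $0$ by dominated convergence.

*Third estimate.* Take the grid point nearest to the motion when it first comes within $3r/8$ of $\gamma$. Given $\gamma$, a point $y$ on the $+$ side is selected with probability at most $Cw(y)$. By the second estimate, $H(y)$ is close to the value of $H$ at the motion, which tends to its boundary limit.

Put $q=w/\bar w\in[0,1]$. Average $q\mathbf 1_{\{H(y)\in I\}}-t_r\,q\,e(y)$ against the weights $\bar w$, with $t_r\to\infty$ slowly. By (3), we can choose $y$ and a limiting conditional law under which
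$$\mathbb E[q;H(y)\in I]\ge p',\qquad\mathbb E[q\,e(y)]\le1/t_r.\tag{4}$$

Translate $y$ to $0$ and scale by $1/r$. The first bound in (4) prevents either boundary arc from having vanishing harmonic measure from $0$, since entering $B(0,1/2)$ would then cross a quadrilateral of large modulus.

Pass to a limit along $r_k\to0$, jointly with $q$ and $H$. The decomposition $\Phi=\Gamma+H$ is preserved, because the functions $H$ are uniformly bounded. At stage $k$, the chosen law is approximated by lattice Dobrushin states of mesh $\delta/r_k$ for every small $\delta$ in the original subsequence. We may thus use the same $\delta=\delta_k$ for $I_1$ and $I_2$.

In the limit, $\nabla H=0$ near $0$ whenever $q>0$. By analyticity, $H$ is then constant on $O$. Together with (4), this gives (a).

In disc coordinates centred at $0$, the point $z_0$ tends to a boundary point $\zeta_0$. The ratio $q$ is at most the probability that a Brownian path from $0$, conditioned to end at $z_0$, stays on the $+$ side.

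Suppose that $\zeta_0$ is not in the open $+$ arc. At each small scale around $\zeta_0$, place a half-disc of fixed relative size on the $-$ arc. By Corollary 8, the size can be chosen so that each half-disc lies on the $-$ side with probability at least $1-\eta$. The conditioned path is independent of $\gamma$ and visits one of them with probability tending to $1$. Hence $\mathbb E[q]\to0$, contrary to (4).

Finally, on $E$ the approximating curves avoid a fixed subdomain containing $0$ and a half-disc at $\zeta_0$. The ratio of Green functions stays bounded below by Hopf's lemma. So $q>0$ on $E$, which gives (b). ∎

### 4.2. Grafting two values

*Proof of Proposition 9.* Suppose that there are two values. Choose intervals $I_i$ around them, and open intervals $\tilde I_i\supset\overline{I_i}$ at positive distance from each other. Let $\mu_k^1,\mu_k^2$ be the sequences given by Lemma 10.

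**Step 1: a local pattern for each value.** A pattern is specified by the following deterministic data:

- a disc $W$ of radius less than $1/50$, and a margin $d>0$;
- a small closed polygon $\ell\subset W$, starting at a point $z_*$;
- a simple polygonal path $T_+$ from $z_*$ to $\partial W$;
- a short arc $T_-\subset\partial W$, disjoint from $T_+$.

For a curve $\xi$ that meets $\ell$, let $\nu_N(\xi)$ be the probe centred at the first points of $\ell$ at distances $2^{-N-1},\dots,2^{-2N}$ from $\xi$. Let $S_N^i$ be the event that $W$ contains a piece $\xi$ of an interface between $\pi^+$ and $\pi^-$, a $\pi^+$ path $P_+$ and a $\pi^-$ path $P_-$, such that:

1. The curves $\xi$ and $P_+$ enclose a pocket $\Pi\ni z_*$ on the $+$ side of $\xi$. For every $z$ on $\ell$ before its first meeting with $\xi$, we have $B(z,{\rm dist}(z,\xi))\subset\Pi$.
2. The path $P_-$ joins the $-$ side of $\xi$ to $T_-$.
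3. The set $\xi\cup P_-$ is at distance at least $d$ from $T_+$, and $\overline\Pi$ is at distance at least $d$ from $T_-$.
4. We have $h(\nu_N(\xi))\in\tilde I_i$.

We claim that the data can be chosen so that, along a subsequence,
$$\liminf_k\mu_k^i(S_N^i)\ge p>0\quad\text{for all large }N.\tag{5}$$

Condition on a curve $\gamma$ for which (a) has positive conditional probability. Uniformise the lattice component of $0$, and divide the circle into many equal arcs. By Beurling's estimate, a fixed fraction of them correspond to pieces of $\gamma$ meeting $B(0,3/4)$. By tightness, only boundedly many of these pieces exceed a given small diameter. So some arc $\Theta$ corresponds to a piece as small as we wish.

Choose $\zeta$ near the middle of $\Theta$ whose ray ends at a point $x$. Take small disjoint half-discs $\Lambda_1,\Lambda_0,\Lambda_2$ on $\Theta$, in this order, with $\Lambda_0$ centred at $\zeta$. Lemma 7(ii) gives $\pi^+$ arms in $\Lambda_1$ and $\Lambda_2$ with probability close to $1$. A seal joining their ends, staying near $\Theta$ and avoiding $\Lambda_0$, produces $P_+$. Let $\xi$ be the piece of $\gamma$ between the ends of $P_+$. By Beurling's estimate, the pocket lies in a small disc, and we let $W$ be its double.

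Let $\ell$ be a tiny square around $x$, started near the ray. Its part before $\gamma$, together with the discs in condition 1, is connected and has small diameter. It therefore lies in $\Lambda_0\subset\Pi$. For $T_+$, follow a path in $O$ from $z_*$ towards $0$. For $P_-$, follow the $-$ side of $\gamma$ until it reaches $\partial W$.

By (2), condition 4 holds on the event in (a), up to a probability that vanishes as $N\to\infty$. For large $N$, this condition does not involve the sealed region. Lemma 4 thus adds the seal to the arms and to condition 4, at a cost independent of $N$. All the data can be taken from a countable family, so one choice gives (5).

**Step 2: both patterns on one curve.** Work under $\mu_k^1$. Translate the two patterns so that the enlarged discs $5W^1,5W^2$ are disjoint and lie in $\{\frac14<|z|<\frac12\}$.

Let $A$ be the event that there are $\pi^+$ arms in two small half-discs flanking $\zeta_0$, and a $\pi^-$ arm in a small half-disc on the $-$ arc. By Lemma 7(ii) and two applications of Lemma 5, the event $A\cap S_N^1\cap S_N^2$ has probability bounded below as $k\to\infty$, uniformly in large $N$.

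Choose disjoint compact connected sets $\mathcal T_\pm$ in the domain as follows.

- The set $\mathcal T_+$ contains $T_+^1$, $T_+^2$ and $\overline{B(0,1/4)}$. It contains and joins the end sets of the two $\pi^+$ arms. It also reaches a half-disc at $\zeta_0$ that the resulting crosscut cuts off.
- The set $\mathcal T_-$ contains $T_-^1$, $T_-^2$ and the end set of the $\pi^-$ arm.
- Each set meets $\overline{W^i}$ only in its own $T^i_\pm$, and avoids the half-discs of the arms of the other sign.

Such sets exist, since each of $\partial W^1$, $\partial W^2$ and the outer boundary needs just one connection of each sign.

Our event is increasing near $\mathcal T_+$ and decreasing near $\mathcal T_-$. By Lemma 4, we may add a $+$seal of $\mathcal T_+$ and a $-$seal of $\mathcal T_-$. The probability remains at least $p''>0$, independently of $N$.

On the resulting event, the two sides of each $\xi^i$ are connected to the walls of the same sign. Hence $\xi^1$ and $\xi^2$ are both pieces of $\gamma$. The curve avoids both pockets, a fixed neighbourhood of $\mathcal T_+$, and the half-disc at $\zeta_0$. So $E$ occurs in the limit, and both probes lie in $O$.

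By condition 1, $\nu_N(\xi^i)$ equals the probe defined by $\gamma$ and $\ell^i$. It is therefore a function of $\gamma$, and (2) applies to it given $\gamma$. By Lemma 10(b), the two probe values differ by $O(N^{-1/2})$ in $L^2$ on $E$. But with probability at least $p''$ they differ by at least ${\rm dist}(\tilde I_1,\tilde I_2)$. This is impossible for large $N$. ∎

## 5. Relation to SLE

*Proof of Theorem 2.* By Corollary 8, we may take a subsequential limit and parametrise it by capacity. Fix $z\in\Omega$, and let $\tau$ be the first time that the curve is at distance $\varepsilon$ from $z$. For all but countably many small $\varepsilon$, this is the limit of the corresponding lattice stopping times. For $s=t\wedge\tau$, Proposition 6 gives $\Phi=\Gamma_s+H_s$ off $\gamma[0,s]$.

By Corollary 8, the curve meets $\partial\Omega$ in a set of zero harmonic measure. Its future also avoids a neighbourhood of almost every prime end of $\Omega\setminus\gamma[0,s]$. Near such a prime end, the slit domain coincides with a component of $\Omega\setminus\gamma$. A probe along the ray then measures the boundary values of both $H_s$ and $H$, so these agree. On $\partial\Omega$, the same argument compares $H_s$ with the initial boundary values.

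By Proposition 9, $H_s+\frac12$ is thus the bounded harmonic function equal to $\pm h_*$ on the two sides of the curve and to $\pm m_\pm$ on the two arcs. In particular, it is determined by $\gamma[0,s]$.

For a radial bump $f$ of mass one in $B(z,\varepsilon/2)$, we obtain
$$H_s(z)=\mathbb E\big[\Phi(f)\mid\gamma[0,s]\big].$$
This is a martingale, and it is continuous because the Loewner chain is. By (K6), the curve is ${\rm SLE}(4,\,m_-/h_*-1,\,m_+/h_*-1)$.

It remains to find $h_*$. For this SLE, Itô's formula gives the standard identity [16]
$$d\langle H_s(z),H_s(z')\rangle=-\frac{8h_*^2}{\pi}\,dG_s(z,z'),$$
where $G_s$ is the Green function of the slit domain. On the other hand, decomposing the variance of $\Phi(f)$ gives
$${\rm Var}\,H_s(f)=v\,\mathbb E\big[G_0(f,f)-G_s(f,f)\big].$$
Hence $h_*^2=\pi v/8=1/g$, whatever the subsequence. The statement about flat walls is (K1). ∎

## 6. The height of a vacant boundary

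For Theorem 1, we must show that a straight boundary with heights $0,1,0,1,\dots$ has continuum height $1/2$. Symmetry only controls the mean. It does not exclude a random choice between a phase of height $0$ and a phase of height $1$. We rule this out using the flat case of Theorem 2, together with a renormalisation modelled on [20].

Set $\delta=1$. Let $\mathcal S(R)$ be the class of states of bound $K\ge2$ whose domain, within $B(0,20R)$, is the half-plane above a flat staircase wall of height $0$. Let $A(R)$ be the event that a $\pi^-$ path in $[-2R,2R]\times[0,R]$ joins a face bordering the wall to the top side. Write $\underline p(R)$ and $\overline p(R)$ for the infimum and the supremum of its probability over $\mathcal S(R)$.

Lemma 5 extends to half-discs on such a wall. Indeed, Lemma 7(ii), applied to $h$ and to $-h$, gives arms of $\omega^{\ge0}$ and $\omega^{\le0}$ from the wall with probability close to $1$. Seals complete them into nested crosscuts, between which lies an $\omega^0$ crosscut. The proof of Lemma 5 then applies with crosscuts in place of circuits.

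**Lemma 11.** *If $g<4$, there are $m\ge2$ and $R_0$ such that $\inf_j\underline p(m^jR_0)>0$.*

*Proof.* Take a state in $\mathcal S(mR)$. Cover $[-mR,mR]\times\{R\}$ by consecutive segments $\tau_i$ of length $50R$. Let $A_i$ be the translate of $A(R)$ centred below $\tau_i$. Let $B_i$ be the event that $\tau_i$ is $-$sealed within distance $R/2$, and is joined to the top of $[-2mR,2mR]\times[0,mR]$ by a $\pi^-$ path in that box. Then $A_i\cap B_i\subset A(mR)$.

We first show that, for some $m$ and all large $R$, uniformly in the state,
$$\sum_i\mathbb P(B_i)\ge2.\tag{6}$$

Consider a square with flat Dobrushin walls, whose $+$ wall is the bottom side. By Theorem 2, its interface converges to ${\rm SLE}(4,\rho,\rho)$ with $\rho=\sqrt g/2-1<0$. This curve meets the wall in a set of positive dimension [21]. With positive probability, some small box on the wall therefore contains a subarc that reaches a fixed positive height and has infinitely many points on the wall.

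Rescale that box to width $2mR$, and transfer the event to our state. Use FKG and a seal to continue the $-$ side of the subarc to the top. We find that, for every $n$, at least $n$ of the $\tau_i$ are joined to the top with probability at least $p$, once $m$ and then $R$ are large. Here $p>0$ does not depend on $n$. By FKG, sealing one $\tau_i$ costs a constant factor. This proves (6).

Fix $i$. In all the other small boxes, reveal the $\pi^-$ clusters attached to the wall. This determines the events $A_j$ for $j\ne i$, and it reveals no height above $1$. Raising the very negative revealed heights gives a state in a translate of $\mathcal S(R)$. So $A_i$ has conditional probability at least $\underline p(R)$.

By the conditional FKG inequality,
$$\mathbb P\big(A(mR)\big)\ge\sum_i\mathbb P\Big(A_i\cap B_i\cap\bigcap_{j\ne i}A_j^c\Big)\ge\underline p(R)\,\big(2-m^2\,\overline p(R)\big).$$

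If $\overline p(R)\le m^{-2}$, it follows that $\underline p(mR)\ge\underline p(R)$. Otherwise, transfer gives $\underline p(R)\ge p'(m)>0$. In that case FKG and (6) give $\underline p(mR)\ge2p'(m)/m$. Finally, $\underline p(R_0)>0$ for large $R_0$, by a bounded local modification as in Corollary 8. ∎

*Proof of Theorem 1.* By Proposition 6, any limit of the field is $\Gamma+H$. Let $x$ be a typical point of a side with heights $0,1$. We show that $H(x)\le1/2$.

The alternating boundary is obtained from a flat staircase of height $1$ by giving the adjacent even faces their lowest value, $0$. Apply Lemma 11 to $h-1$, and join two arms by a seal. Inside an $M$-circuit around $x$, this gives with probability at least $p(M)$ a crosscut of $\omega^{\le0}$ around $x$, at a comparable scale, ending on boundary faces of height $0$. We repeat this over many scales, as in Lemma 7(i). For any $r$, such a crosscut then exists in $B(x,r)\setminus B(x,r')$ with probability tending to $1$ as $r'\to0$, after $\delta\to0$.

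Inside the outermost such crosscut, the law lies below the one in which the crosscut is flat at height $0$. Now take a rectangle standing on the same boundary line and centred above $x$, with heights $0,1$ all around. The law with a flat crosscut is obtained from this state by conditioning the crosscut to lie in $\omega^0$.

In the rectangle, the mean of $h(z)$ given $|h|$ and $\omega^0$ equals $|h(z)|$ if the sign cluster of $z$ reaches a positive boundary face, and $0$ otherwise. By Lemma 2(i), the conditioning therefore lowers the mean.

We may choose the rectangle so that reflection in its axis exchanges the parities of the faces. Combined with $h\to1-h$, this reflection preserves the state. So a probe on the axis has mean $1/2+o(1)$. Sending the probe to $x$, we obtain
$$\mathbb E\big[H(x)\mid\Phi\text{ outside }B(x,r)\big]\le1/2 .$$

Since $H(x)$ is determined by $\Phi$, letting $r\to0$ gives $H(x)\le1/2$. Applying this to $1-h$ gives the reverse inequality. Applying both to $h+2$ gives $H=-3/2$ on the other arc.

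The edges around the boundary faces of height $1$ lie in $\pi^+$ and line that arc with a $+$ wall. The other arc is a $-$ wall by symmetry. Theorem 2 thus applies, with $m_\pm=1$. ∎

## 7. Conclusion

We have proved the conjecture of [1] for the isotropic AT model at every $4/3<g<4$, in polygons aligned with the medial lattice. The limit curve has $\kappa=4$, and hence dimension $3/2$, in agreement with the transfer-matrix data of [1]. The half-gap $1/\sqrt g$ holds in arbitrary simply connected domains and includes the four-state Potts point.

Three cases are not covered.

- At $g=4$, the flat-boundary curve does not touch the wall. Our proof of Lemma 11 then fails, and the height of a vacant boundary remains undetermined.
- For boundaries in other directions, the reflection used in Section 6 is not available. We make no claim that $m_\pm=1$ there.
- Anisotropic weights would require the corresponding versions of (K1)–(K4).

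## References

[1] Y. Ikhlef and M. A. Rajabpour, *Discrete holomorphic parafermions in the Ashkin-Teller model and SLE*, arXiv:1009.3374.

[2] O. Schramm, Israel J. Math. **118** (2000) 221.

[3] S. Smirnov, Ann. of Math. **172** (2010) 1435.

[4] O. Schramm and S. Sheffield, *Contour lines of the two-dimensional discrete Gaussian free field*, Acta Math. **202** (2009) 21.

[5] Y. Ikhlef and J. Cardy, *Discretely holomorphic parafermions and integrable loop models*, arXiv:0810.5037.

[6] H. Duminil-Copin, K. K. Kozlowski, P. Lammers and I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[7] OpenAI, *The joint scaling limit of critical Ashkin-Teller currents*, and *The Gaussian free field limit of the balanced six-vertex model with variance multiplier 1/arcsin(c/2)*, preprints (2026), github.com/openai/math.

[8] E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, *Conformal invariance of the six-vertex model's height function*, arXiv:2610.07454.

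[9] T. Alcalde López, L. Heeney and M. Lis, *The Ising magnetisation field and the Gaussian free field*, arXiv:2602.05886.

[10] H. Duminil-Copin, M. Lis and W. Qian, *Conformal invariance of double random currents I, II*.

[11] E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu, *Conformal invariance of the planar four-state Potts model and its random-cluster representation*, arXiv:2610.08507.

[12] OpenAI, *Conformal limits of critical square-lattice random-cluster interfaces*, preprint (2026).

[13] OpenAI, *Uniform real Lipschitz surfaces on the triangular lattice*, and *The Gaussian free field limit of integer Lipschitz heights with two-arc boundary data*, preprints (2026).

[14] H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara, *Delocalization of the height function of the six-vertex model*, arXiv:2012.13750.

[15] A. Kemppainen and S. Smirnov, *Random curves, scaling limits and Loewner evolutions*, Ann. Probab. **45** (2017) 698.

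[16] J. Miller and S. Sheffield, *Imaginary geometry I*, Probab. Theory Related Fields **164** (2016) 553.

[17] P. Lammers and S. Ott, *Delocalisation and absolute-value-FKG in the solid-on-solid model*, Probab. Theory Related Fields **188** (2024).

[18] H. Kesten, *Scaling relations for 2D-percolation*, Comm. Math. Phys. **109** (1987) 109.

[19] J. Aru and E. Powell, *A characterisation of the continuum Gaussian free field in arbitrary dimensions*, J. Éc. polytech. Math. **9** (2022).

[20] H. Duminil-Copin, I. Manolescu and V. Tassion, *Planar random-cluster model: fractal properties of the critical phase*, Probab. Theory Related Fields **181** (2021) 401.

[21] J. Miller and H. Wu, *Intersections of SLE paths: the double and cut point dimension of SLE*, Probab. Theory Related Fields **167** (2017) 45.
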